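\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,esint}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\aav}[1]{\left\langle\!\!\left\langle #1\right\rangle\!\!\right\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Perpetual flux cutoff and eigenvalue bounds by the total negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Upper bounds for Laplace eigenvalues in terms of Ricci curvature have required its negative part $\rho$ to be controlled pointwise, in $L^p$ with $p>n/2$, or in the Kato class. We show that the mean value of $\rho$ is enough. Every closed Riemannian $n$-manifold of volume $V$ satisfies
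\[
\lambda_k\le C_n\Big(\frac1V\int\rho+\Big(\frac kV\Big)^{2/n}\Big).
\]
The tool is a perpetual cutoff of the flux in the heat equation. We also bound the heat trace from below with the sharp leading constant, and we show that $L^1$ cannot be replaced by $L^p$ for any $p<1$.
\end{abstract}

\section{Introduction}

Bounding Laplace eigenvalues from above in terms of the volume is a classical problem (see \cite{YY80,Kor93,Has11} for surfaces and conformal classes, \cite{Che75,Bus79} for pointwise Ricci bounds, and \cite{Gal88,PS98,Aub07} for integral Ricci bounds).

Let $M$ be a closed Riemannian $n$-manifold of volume $V$, and let $\rho\ge0$ be the negative part of the lowest eigenvalue of the Ricci tensor. The model result is Buser's inequality \cite{Bus79},
\[
\lambda_k\le C_n\big(\max\rho+(k/V)^{2/n}\big).
\]
A tiny region of strongly negative curvature makes this bound useless. On surfaces there is a remedy. The work of Yang--Yau, Korevaar and Hassannezhad \cite{YY80,Kor93,Has11} gives $\lambda_kV\le C(\text{genus}+k)$, so by Gauss--Bonnet one may replace $\max\rho$ by the mean of $\rho$. For $n\ge3$, topology alone gives no bound \cite{CD94}. The question remains whether $\int\rho$ can play the role of the genus.

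The known methods do not reach this case. Comparison theory works when $\rho$ is small in $L^p$ for some $p>n/2$ \cite{Gal88,PS98,Aub07}, or small in the Kato sense \cite{Car19,Ros19}. These hypotheses imply volume doubling, which supplies test functions. The $L^1$ norm cannot do so, because a neck of radius $r$ contributes only $O(r^{n-2})$ to $\int\rho$. For $n\ge3$ we know of no earlier bound, even for $k=1$, which involves only the volume and an $L^p$ norm of $\rho$ with $p\le n/2$. Weaker integral control of $\rho$ has recently been used for singular K\"ahler metrics \cite{CCH25,GSS26}, where the complex structure provides further estimates.

Our starting point is M\"unch's perpetual cutoff method for graphs \cite{Mun18}. There, the heat semigroup is cut off at every instant. The resulting non-linear flow does not see the curvature on an exception set and behaves like the heat flow elsewhere. We keep this principle, but we cut off the speed of the heat flux instead of the values of the solution. The exception set is then chosen by the solution itself: it is the set where the speed limit is active. Under the cutoff, negative curvature enters the Bochner formula only through $\int\rho$, see Section~\ref{sec:cutoff}.

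In Theorem~\ref{thm:main}, we answer the question above by proving
\[
\lambda_k\le C_n\Big(\fint_M\rho+\Big(\frac kV\Big)^{2/n}\Big)
\]
for all closed manifolds and all $k\ge1$. No smallness is needed, and nothing is assumed on the diameter, the injectivity radius or the Sobolev constant. The same theorem gives
\[
\tr e^{t\Delta}\ge\frac V{(4\pi t)^{n/2}}\Big(1-C_n\Big(t\fint_M\rho\Big)^{1/(400n)}\Big),
\]
which for $\rho=0$ is the sharp trace bound that follows from Cheeger--Yau \cite{CY81}. The power of $k$ in the eigenvalue bound is that of Weyl's law, and Proposition~\ref{pro:sharp} shows that the $L^1$ norm is optimal.

The route is as follows. The cutoff gives a Li--Yau inequality with small $L^1$ error for bounded initial data (Section~\ref{sec:LY}). We transfer it to the heat kernel by an induction over scales (Section~\ref{sec:kernel}), and we then count eigenvalues (Section~\ref{sec:eigen}). Section~\ref{sec:discussion} collects some open questions.

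\section{Setup and notation}

Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\ge2$ and volume $V$. We let $\rho(x)$ be the least non-negative number with $\Ric_x\ge-\rho(x)g_x$. We write $\fint=\frac1V\int_M$, and the norms $\|\cdot\|_p$ refer to this normalized measure. We fix a number $\eps>0$ with
\[
\fint\rho\le\eps .
\]
The letters $C,c$ denote positive constants depending only on $n$.

The eigenvalues of $-\Delta=-\dv\nabla$ are $0=\lambda_0<\lambda_1\le\lambda_2\le\ldots$, and $P_t=e^{t\Delta}$ has kernel $p_t(x,y)$. The spectral theorem gives
\begin{equation}\label{eq:spectral}
\|\nabla P_tf\|_2\le t^{-1/2}\|f\|_2,\qquad \|\Delta P_tf\|_2\le t^{-1}\|f\|_2 .
\end{equation}
We use the Bochner formula for vector fields $X,Z$ in the form
\begin{equation}\label{eq:bochner}
\dv(\nabla_ZX)=Z\cdot\nabla\dv X+\tr(\nabla Z\circ\nabla X)+\Ric(Z,X).
\end{equation}
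For smooth $u>0$ and $t>0$, we define the \emph{Li--Yau defects}
\[
\Lambda_t(u):=\Big(\frac{|\nabla u|^2}u-\Delta u-\frac n{2t}u\Big)_+,\qquad
\cE_t(u):=u\Lambda_t(u)=\Big(|\nabla u|^2-u\Delta u-\frac n{2t}u^2\Big)_+ .
\]
Both are set to zero for $u\equiv0$. If $\rho=0$, they vanish for $u=P_tf$ with $f\ge0$, by \cite{LY86}.

\section{Li--Yau defect and monotonicity}

We record three elementary facts. The second is a version with error terms of a standard consequence of the Li--Yau inequality.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item $\Lambda_t(u)$ is a convex and positively $1$-homogeneous function of $(u,\nabla u,\Delta u)$. In particular, $\Lambda_t(\int u_i\,d\mu(i))\le\int\Lambda_t(u_i)\,d\mu(i)$.
\item Let $q_t>0$ be smooth, and let $G\ge0$ be non-decreasing and $C^1$. Let $Z$ be a constant positive multiple of $t^{n/2}q_t$, and put $\beta:=ZG'(Z)$. Then
\[
\partial_t\int q_tG(Z)\ge-\int\beta\,\Lambda_t(q_t)-\int(G(Z)+\beta)\,|(\partial_t-\Delta)q_t| .
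\]
\item For smooth $u$ and Lipschitz $\omega$,
\[
\fint\omega|\nabla u|^2\le\|u\|_\infty\big(\|\omega\|_2\|\Delta u\|_2+\|\nabla\omega\|_2\|\nabla u\|_2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i) holds because $(u,\xi)\mapsto|\xi|^2/u$ is convex and $1$-homogeneous. For (ii), we have $\partial_t(qG(Z))=(G+\beta)\partial_tq+\frac n{2t}\beta q$ and $\int G\Delta q=-\int\beta|\nabla q|^2/q$. Hence
\[
\partial_t\int qG(Z)=\int\beta\Big(\Delta q-\frac{|\nabla q|^2}q+\frac n{2t}q\Big)+\int(G+\beta)(\partial_t-\Delta)q .
\]
Claim (iii) follows from $\fint\omega|\nabla u|^2=-\fint u\dv(\omega\nabla u)$.
\end{proof}

\section{Perpetual flux cutoff}\label{sec:cutoff}

The heat equation $\partial_tu=\dv(u\nabla\log u)$ moves mass with speed $|\nabla\log u|$. We cut off this speed. Flux-limited equations of this kind go back to \cite{Ros92,Bre03}, and Li--Yau computations for non-linear diffusions appear in \cite{KN09}.

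In this section, assume $\eps\le1$ and put
\[
\theta:=\eps^{1/13},\qquad L:=\theta^{-6},\qquad\delta:=\frac\eps{\eps+\max\rho}.
\]
Choose a smooth function $a$ on $[0,\infty)$ with $a(v)=v$ on $[0,L]$, with $\delta\le a'\le1$, and with $a'=\delta$ on $[2L,\infty)$. The \emph{cutoff speed} is
\[
\psi(v):=\frac2v\int_0^va(s)\,ds=2\int_0^1a(sv)\,ds .
\]
Then $\psi(v)=v$ on $[0,L]$, and
\begin{equation}\label{eq:psi}
\delta\le\psi'\le1,\qquad(v\psi)'=2a,\qquad\psi\le2a,\qquad a\le2L+\delta v .
\end{equation}
The small slope $\delta$ only serves to keep solutions smooth.

Fix a measurable $f:M\to[0,1]$ and let $\bar u_t:=P_{t+\theta}(\theta+(1-\theta)f)$. The \emph{cutoff flow} is the solution of
\[
\partial_tu=\dv(uX),\qquad u_0=\bar u_0,
\]
where
\[
w:=\log u,\qquad v:=|\nabla w|,\qquad\nu:=\nabla w/v,\qquad X:=\psi(v)\nu .
\]
On $\{v\le L\}$ we have $uX=\nabla u$. The derivative of the flux $uX$ with respect to $\nabla u$ is
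\[
A:=\psi'\,\nu\otimes\nu+\frac\psi v(I-\nu\otimes\nu),\qquad\delta\le A\le1 .
\]
The maximum principle gives $\theta\le u\le1$. In this range, the flux and its derivatives in $x$ and $u$ are $O(|\nabla u|)$. So the equation is quasilinear and uniformly parabolic with natural growth, and it has a smooth solution for all times \cite[Chapter~V]{LSU68}. We take no quantitative estimate from that theory.

Let $H:=\nabla^2w$, so that $\nabla X=AH$. We set
\[
Q:=-\dv X,\qquad S:=\tr(AHAH)=|A^{1/2}HA^{1/2}|^2 .
\]
Then
\begin{equation}\label{eq:S}
Q^2\le nS,\qquad(\psi'H(\nu,\nu))^2\le S,\qquad S=|H|^2\text{ on }\{v\le L\}.
\end{equation}
The \emph{exception set} and its cutoff function are
\[
B:=\{v>L/2\}\subset[0,2]\times M,\qquad\phi:=\min\big(1,(2-2v/L)_+\big).
\]
Thus $\phi=1$ outside $B$, and $\phi=0$ on $\{v\ge L\}$. We abbreviate $\iint:=\int_0^2\fint$.

\begin{theorem}\label{thm:cutoff}
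The cutoff flow and the difference $z:=u-\bar u$ satisfy the following.
\begin{enumerate}[(i)]
\item $\iint u\psi v\le1$ and $\iint u\rho a^2\le C\theta$.
\item $\iint uS\le C\theta^{-2}$.
\item $\iint1_B\big(1+u|Q|+|\partial_tu|+|\partial_t\bar u|\big)+\iint|\nabla\phi|^2\le C\theta^4$.
\item $\fint u\,(Q-\frac n{2t})_+\le C\theta$ for $t\in[1,2]$.
\item $\sup_{t\le2}\|z_t\|_2^2+\iint\phi^2|\nabla z|^2\le C\theta^4$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with some identities. Put $Y:=A\nabla w=v\psi'\nu$. By \eqref{eq:psi}, $\tilde X:=X+Y=2a(v)\nu$. Hence $\nabla\tilde X=\tilde AH$, where $\tilde A\ge0$, and $\tilde A=2I$ on $\{v\le L\}$. The flow equation gives
\begin{equation}\label{eq:w}
\partial_tw=-Q+X\cdot\nabla w=-Q+\psi v,\qquad\nabla\partial_tw=-\nabla Q+H\tilde X .
\end{equation}
For every smooth function $F$ of space and time, it also gives
\begin{equation}\label{eq:transport}
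\partial_t\fint uF=\fint u(\partial_tF-X\cdot\nabla F).
\end{equation}

We prove (i). We have $\partial_t\fint u\log u=-\fint u\psi v$ and $-1/e\le u\log u\le0$, which gives the first bound. By \eqref{eq:psi}, $a^2\le8L^2+2\delta\psi v$. Since $u\le1$,
\[
\iint u\rho a^2\le16L^2\eps+2\delta\max\rho\le18\theta .
\]
The fields $X$ and $\tilde X$ are non-negative multiples of $\nu$, so
\begin{equation}\label{eq:ric}
-\Ric(X,X)\le4\rho a^2,\qquad-\Ric(\tilde X,X)\le4\rho a^2 .
\end{equation}
These are the only curvature terms that will occur.

We prove (ii). Let $\Psi(v):=\int_0^v\psi\le v^2/2$. By \eqref{eq:w} and \eqref{eq:transport},
\[
\partial_t\fint u\Psi(v)=\fint u\,(-X\cdot\nabla Q+X\cdot HY).
\]
Here $uX\cdot HY=\nabla_XX\cdot\nabla u$. Integrating this term by parts and using \eqref{eq:bochner}, we get
\[
\partial_t\fint u\Psi(v)=-\fint u\,\big(S+\Ric(X,X)\big).
\]
At time zero, $\fint u\Psi(v)\le\theta^{-1}\|\nabla\bar u_0\|_2^2\le\theta^{-2}$ by \eqref{eq:spectral}. Now (ii) follows from (i) and \eqref{eq:ric}.

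We prove (iii). On $B$ we have $v\ge\psi\ge L/2$. So (i) gives $\iint1_Bu\le4\theta^{12}$ and $\iint1_B\le4\theta^{11}$. By Cauchy--Schwarz, (ii), \eqref{eq:S} and $\|\Delta\bar u_t\|_2\le\theta^{-1}$,
\[
\iint1_Bu|Q|\le C\theta^5,\qquad\iint1_B|\partial_t\bar u|\le C\theta^{9/2}.
\]
Next, integration by parts, \eqref{eq:S} and $\psi\le v$ give
\begin{align*}
\fint u\psi^3v=-\fint u\dv(\psi^2X)&=\fint u\psi^2\big(Q-2\psi'H(\nu,\nu)\big)\\
&\le C\Big(\fint u\psi^3v\Big)^{1/2}\Big(\fint uS\Big)^{1/2}.
\end{align*}
Therefore $\iint1_Bu\psi v\le CL^{-2}\iint uS\le C\theta^{10}$. This bounds the term with $\partial_tu=u(\psi v-Q)$. Finally, $|\nabla\phi|^2\le4L^{-2}S$ almost everywhere, and $u\ge\theta$. Hence $\iint|\nabla\phi|^2\le C\theta^9$.

We prove (iv). By \eqref{eq:w}, $\partial_tX=A\nabla\partial_tw=-A\nabla Q+\nabla_{\tilde X}X$. So \eqref{eq:bochner} yields
\[
\partial_tQ=\dv(A\nabla Q)+\tilde X\cdot\nabla Q-\tilde S-\Ric(\tilde X,X),\qquad\tilde S:=\tr(\tilde AHAH)\ge0 .
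\]
Let $\chi$ be smooth and convex, and put $F:=\chi(Q-\frac n{2t})$. We have $u\dv(A\nabla F)+uY\cdot\nabla F=\dv(uA\nabla F)$, which integrates to zero. Thus \eqref{eq:transport} gives
\[
\partial_t\fint uF\le\fint u\chi'\Big(\frac n{2t^2}-\tilde S-\Ric(\tilde X,X)\Big).
\]
We let $\chi$ tend to the positive part, with $\chi'\to1_{(0,\infty)}$. Consider a point with $Q>\frac n{2t}$. If $v\le L$ there, then $\tilde S=2|H|^2\ge2Q^2/n$, and so
\[
\frac n{2t^2}-\tilde S\le-\frac2t\Big(Q-\frac n{2t}\Big).
\]
If $v>L$, the same holds after adding $2Q/t$ on the right, since $\tilde S\ge0$. Hence $E(t):=\fint u(Q-\frac n{2t})_+$ satisfies, in the sense of distributions,
\[
\partial_t(t^2E)\le2t\fint1_Bu|Q|+4t^2\fint u\rho a^2 .
\]
As $Q$ is bounded, $E$ vanishes for small $t$. So (iv) follows from (i) and (iii).

It remains to prove (v). We have $\partial_tz=\dv(uX-\nabla\bar u)$, and $uX-\nabla\bar u=\nabla z$ wherever $\phi>0$. Since $|z|\le1$,
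\[
\fint\phi^2z\,\partial_tz=-\fint\nabla(\phi^2z)\cdot\nabla z\le-\frac12\fint\phi^2|\nabla z|^2+2\fint|\nabla\phi|^2 .
\]
Moreover, $(1-\phi^2)z\,\partial_tz\le1_B(|\partial_tu|+|\partial_t\bar u|)$. We add the two estimates and integrate in time. Since $z_0=0$, claim (v) follows from (iii).
\end{proof}

\section{Li--Yau estimates}\label{sec:LY}

By Theorem~\ref{thm:cutoff}, the cutoff flow almost satisfies the Li--Yau inequality and stays close to the heat flow. We combine these two facts.

\begin{theorem}\label{thm:LY}
For every measurable $f:M\to[0,1]$ and every $t>0$,
\[
\fint\cE_t(P_tf)\le\frac Ct(\eps t)^{1/13}.
\]
\end{theorem}

\begin{proof}
By scaling, let $t=1$. By \eqref{eq:spectral}, we may assume $\eps\le1$. We use the notation of Section~\ref{sec:cutoff}, and we write $\mathcal B(h):=|\nabla h|^2-h\Delta h-\frac n2h^2$.

Let $s\in J:=[1,1+\theta]$. By the spectral theorem, the function $\bar u_s-P_1f$, its gradient and its Laplacian have $L^2$ norms at most $C\theta$. Hence
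\begin{equation}\label{eq:B}
\|\mathcal B(\bar u_s)-\mathcal B(P_1f)\|_1\le C\theta .
\end{equation}
We have $u\partial_su=u^2(\psi v-Q)$ and $u^2\psi v\ge\phi^2|\nabla u|^2$. Therefore
\[
\phi^2|\nabla u|^2-\tfrac12\partial_s(u^2)-\tfrac n2u^2\le u\big(Q-\tfrac n{2s}\big)_+ .
\]
As $|\nabla u|^2\ge|\nabla\bar u|^2-2|\nabla z||\nabla\bar u|$, this implies
\[
\mathcal B(\bar u_s)\le u\big(Q-\tfrac n{2s}\big)_++(1-\phi^2)|\nabla\bar u|^2+2\phi|\nabla z||\nabla\bar u|+n|z|+\tfrac12\partial_s(u^2-\bar u^2).
\]
We average over $s\in J$ and bound the $L^1$ norm of each term on the right by $C\theta$, using Theorem~\ref{thm:cutoff}. The first term is covered by (iv). The second is covered by (iii) and Lemma~\ref{lem:basic}(iii) with $\omega=1-\phi^2$. The third and fourth are covered by (v). The average of the last term is at most $\theta^{-1}(|z_1|+|z_{1+\theta}|)$ in absolute value, so (v) applies again. Together with \eqref{eq:B}, we obtain $\fint\mathcal B(P_1f)_+\le C\theta$.
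\end{proof}

The error in Theorem~\ref{thm:LY} does not get smaller when $f$ has small support. We repair this on average by applying the theorem to a random union of sets.

\begin{theorem}\label{thm:family}
Let $(I,\mu)$ be a finite measure space. Let $(U_i)_{i\in I}$ be a measurable family of subsets of $M$ with $\int_I1_{U_i}(y)\,d\mu=1$ for all $y\in M$. Then for every $t>0$,
\[
\int_I\fint\cE_t(P_t1_{U_i})\,d\mu\le\frac Ct(\eps t)^{1/39}.
\]
\end{theorem}

\begin{proof}
Write $m_i:=\vol(U_i)/V$, so that $\int m_i\,d\mu=1$. As before, we may assume $t=1$ and $\eps\le1$. Put $u_i:=P_11_{U_i}$ and $\ell:=\eps^{2/39}$. Let $\Pi$ be a Poisson process on $I$ with intensity $\ell\mu$, and define
\[
N:=\sum_{i\in\Pi}1_{U_i},\qquad W_\Pi:=\ell+P_1\min(N,1),\qquad W':=P_1(N-4)_+ .
\]
Each $N(y)$ is a Poisson variable of mean $\ell$. Thus, after adding a fixed index $i$ to $\Pi$,
\[
\mathbb E\,W_{\Pi+i}=e^{-\ell}(u_i+\theta),\qquad\theta:=e^\ell(1+\ell)-1\le5\ell .
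\]
By Lemma~\ref{lem:basic}(i), $e^{-\ell}\Lambda_1(u_i+\theta)\le\mathbb E\Lambda_1(W_{\Pi+i})$. The Mecke formula \cite[Theorem~4.1]{LP18} states that $\mathbb E\sum_{i\in\Pi}\Xi(i,\Pi)=\ell\int\mathbb E\,\Xi(i,\Pi+i)\,d\mu$ for $\Xi\ge0$. Since $\sum_{i\in\Pi}u_i=P_1N\le4W_\Pi+W'$, it gives
\[
\ell e^{-\ell}\int_I\fint u_i\Lambda_1(u_i+\theta)\,d\mu\le4\,\mathbb E\fint\cE_1(W_\Pi)+\mathbb E\fint W'\Lambda_1(W_\Pi).
\]
The first term on the right is at most $C\eps^{1/13}=C\ell^{3/2}$, by Theorem~\ref{thm:LY} applied to $W_\Pi/2$. For the second, we use $\Lambda_1(W_\Pi)\le|\nabla W_\Pi|^2/\ell+|\Delta W_\Pi|$, Lemma~\ref{lem:basic}(iii) and \eqref{eq:spectral}. They bound it by
\[
C\ell^{-1}\,\mathbb E\|(N-4)_+\|_2\le C\ell^{3/2},
\]
because $\mathbb E(N(y)-4)_+^2\le C\ell^5$. Hence $\int_I\fint u_i\Lambda_1(u_i+\theta)\,d\mu\le C\ell^{1/2}$.

To remove $\theta$, note that
\[
\cE_1(u_i)\le u_i\Lambda_1(u_i+\theta)+\frac{\theta|\nabla u_i|^2}{u_i+\theta}+\frac n2\theta u_i .
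\]
By \eqref{eq:spectral} and $\log(1+s)\le\sqrt s$,
\[
\fint\frac{|\nabla u_i|^2}{u_i+\theta}=-\fint\Delta u_i\,\log(1+u_i/\theta)\le\theta^{-1/2}m_i .
\]
Integration over $I$ gives the bound $C\ell^{1/2}=C\eps^{1/39}$.
\end{proof}

\section{Heat kernel estimates}\label{sec:kernel}

For a kernel $q(x,y)$, derivatives act on $y$, and we write $\av q:=\frac1V\int_M\int_Mq\,dy\,dx$. For $s>0$, we decompose $p_s$ into the \emph{layers}
\[
U_{x,h}:=\{y:p_s(x,y)>h\},\qquad(x,h)\in M\times(0,\max p_s),\qquad d\mu:=dx\,dh .
\]
As $\int p_s(x,y)\,dx=1$, this family satisfies the hypothesis of Theorem~\ref{thm:family}.

The defect $\cE$ is quadratic, so it gives no information about mass of very low density. We must therefore exclude that the layers are so fragmented that they dissolve at once. We measure fragmentation by the \emph{roughness}
\[
R(s,r):=\av{\int_M|p_s(x,y)-p_s(x,y')|\,p_r(y,y')\,dy'} .
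\]
The layer cake formula gives
\begin{equation}\label{eq:R}
R(s,r)=2\int\fint1_{U_{x,h}}\big(1-P_r1_{U_{x,h}}\big)\,d\mu .
\end{equation}
Finally, we set
\[
\gamma:=\frac1{200n},\qquad\sigma(t):=(\eps t)^\gamma .
\]
The next lemma turns small roughness at one scale into a Li--Yau inequality at a much larger scale.

\begin{lemma}\label{lem:step}
There is $\sigma_0\in(0,1/2]$, depending only on $n$, with the following property. Let $\sigma:=\sigma(t)\le\sigma_0$, and put $s:=\sigma t$ and $\omega:=R(s,\sigma^2s)+\sigma$. Then there are kernels $0<q_T\le p_T$ for $T\in[t,2t]$, smooth in $(T,y)$, such that
\begin{enumerate}[(i)]
\item $\av{p_T-q_T}\le C\omega$ for all $T\in[t,2t]$,
\item $\int_t^{2t}\av{|(\partial_T-\Delta)q_T|+\Lambda_T(q_T)}dT\le C\omega$,
\item $\av{|\nabla q_t|^2/q_t}\le5n/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_\tau:=P_\tau1_{U_{x,h}}$ for the layers of $p_s$. For functions depending also on $h$, write $\aav F:=\av{\int F\,dh}=\int\fint F\,d\mu$. Then $p_{s+\tau}=\int u_\tau\,dh$ and $\aav{u_\tau}=1$. Put
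\[
r:=\sigma^2s,\qquad\theta_\tau:=\sigma(r/\tau)^{n/2},\qquad\theta:=2^{-n/2}\sigma^{2n+2}.
\]
For $\tau\le2t$ we have $\theta\le\sigma^2\theta_\tau$. Also $(\eps t)^{1/39}\le\sigma^{2n+3}$. So Theorem~\ref{thm:family} gives
\begin{equation}\label{eq:err}
\theta^{-1}\aav{\cE_\tau(u_\tau)}\le\frac{C\sigma}\tau\Big(\frac\tau t\Big)^{1/39}\qquad\text{for }0<\tau\le2t .
\end{equation}

We first show that little mass reaches low densities. Let
\[
D(\tau):=\aav{\frac{u_\tau\theta_\tau}{u_\tau+\theta_\tau}}.
\]
For $u\in[0,1]$ we have $\min(u,\sigma)\le2u(1-u)+2\sigma u$. With $U=U_{x,h}$, we also have $u_r(1-u_r)\le1_U(1-u_r)+1_{M\setminus U}u_r$, and the last two terms have the same integral. Hence \eqref{eq:R} gives $D(r)\le2\omega$.

Now apply Lemma~\ref{lem:basic}(ii) with $Z=u_\tau/\theta_\tau$ and $G(Z)=Z/(1+Z)$. Here $\beta\le Z$, and $D=1-\aav{u_\tau G(Z)}$. We get $D'(\tau)\le\theta_\tau^{-1}\aav{\cE_\tau(u_\tau)}$. By \eqref{eq:err}, $D\le C\omega$ on $[r,2t]$.

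The quantity $\theta\log(1+u/\theta)$ is at most $2u\theta_\tau/(u+\theta_\tau)$ if $u\le\theta_\tau$. Otherwise it is at most $\sqrt{\theta u}\le\sigma u$. Therefore
\begin{equation}\label{eq:low}
\aav{\frac{\theta u_\tau}{u_\tau+\theta}}\le\aav{\theta\log(1+u_\tau/\theta)}\le C\omega\qquad\text{for }\tau\in[r,2t].
\end{equation}
The time derivative of the middle expression is $\aav{\theta|\nabla u_\tau|^2/(u_\tau+\theta)^2}$, so
\begin{equation}\label{eq:lowgrad}
\int_r^{2t}\aav{\frac{\theta|\nabla u_\tau|^2}{(u_\tau+\theta)^2}}d\tau\le C\omega .
\end{equation}

For $T\in[t,2t]$, put $\tau:=T-s\in[t/2,2t]$ and define
\[
q_T:=\int\Theta(u_\tau)\,dh,\qquad\Theta(u):=\frac{u^2}{u+\theta}.
\]
Since $u-\Theta(u)=\theta u/(u+\theta)$, claim (i) follows from \eqref{eq:low}.

We prove (ii). Direct computation gives
\begin{gather*}
\Theta''=\frac{2\theta^2}{(u+\theta)^3},\qquad
\frac{\Theta'^2}\Theta-\Theta''-\frac{\Theta'}u=\frac{\theta u}{(u+\theta)^3},\\
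u\Theta'-\Theta=\frac{\theta u^2}{(u+\theta)^2},\qquad0\le\frac{\Theta'}u\le\frac2\theta .
\end{gather*}
As $(\partial_\tau-\Delta)\Theta(u)=-\Theta''|\nabla u|^2$, the first part of (ii) follows from \eqref{eq:lowgrad}. For the second part, we insert $-\Delta u\le-|\nabla u|^2/u+\frac n{2\tau}u+\cE_\tau(u)/u$ into
\[
\frac{|\nabla\Theta(u)|^2}{\Theta(u)}-\Delta\Theta(u)=\Big(\frac{\Theta'^2}\Theta-\Theta''\Big)|\nabla u|^2-\Theta'\Delta u .
\]
Using $1/\tau-1/T\le2\sigma/t$, we find
\[
\Lambda_T(\Theta(u))\le\frac{\theta|\nabla u|^2}{(u+\theta)^2}+\frac nt\,\frac{\theta u}{u+\theta}+\frac{n\sigma}tu+\frac2\theta\cE_\tau(u).
\]
Lemma~\ref{lem:basic}(i) and \eqref{eq:err}--\eqref{eq:lowgrad} now give (ii).

We prove (iii), where $\tau=(1-\sigma)t$. We have $\Theta'^2/\Theta\le4/(u+\theta)$ and $\int\frac u{u+\theta}\Delta u\le0$. By Cauchy--Schwarz, the definition of $\cE_\tau$, and \eqref{eq:err},
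\[
\av{\frac{|\nabla q_t|^2}{q_t}}\le4\aav{\frac{|\nabla u|^2}{u+\theta}}\le4\aav{\frac{u\Delta u+\frac n{2\tau}u^2+\cE_\tau(u)}{u+\theta}}\le\frac{2n}\tau+\frac{C\sigma}t .
\]
This is at most $5n/t$ if $\sigma_0$ is small enough.
\end{proof}

From now on, let $G(Z):=Z$ for $Z\le1$ and $G(Z):=2-1/Z$ for $Z\ge1$. This function is $C^1$ and increasing, with $G\le\min(Z,2)$ and $G+ZG'\le2$. We measure the concentration of the heat kernel by
\[
\cM(t):=\av{p_t\,G\big((4\pi t)^{n/2}p_t\big)} .
\]

\begin{theorem}\label{thm:kernel}
There is $\sigma_1>0$, depending only on $n$, such that whenever $\sigma(t)\le\sigma_1$,
\begin{enumerate}[(i)]
\item $R(t,r)\le\sqrt{\sigma(t)}+\sqrt{10nr/t}$ for all $r>0$,
\item $\cM(t)\ge2^{-n/2}-C\sqrt{\sigma(t)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove (i) by induction over scales. Suppose that $0<q\le p_t$ and $\av{|\nabla q|^2/q}\le5n/t$. For fixed $x$, the spectral theorem gives
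\[
\int_M\int_M\big(\sqrt{q(x,y)}-\sqrt{q(x,y')}\big)^2p_r(y,y')\,dy\,dy'\le\frac r2\int_M\frac{|\nabla q|^2}q .
\]
The same double integral with a plus sign is at most $4$. So Cauchy--Schwarz yields
\begin{equation}\label{eq:renew}
R(t,r)\le2\av{p_t-q}+\sqrt{10nr/t}.
\end{equation}

The Li--Yau inequality \cite{LY86} with $\kappa:=\max\rho$ states that
\[
\frac{|\nabla p_t|^2}{p_t}-2\Delta p_t\le\Big(\frac{2n}t+4n\kappa\Big)p_t .
\]
After integration, it allows the choice $q=p_t$ in \eqref{eq:renew} when $\kappa t\le3/4$. This proves (i) for all small $t$.

Now let $\sigma:=\sigma(t)\le\sigma_1\le\sigma_0$, and suppose that (i) holds at $s=\sigma t$. Since $\sigma(s)=\sigma^{1+\gamma}$, the number $\omega$ of Lemma~\ref{lem:step} satisfies
\[
\omega\le\sigma^{(1+\gamma)/2}+C\sigma .
\]
If $\sigma_1$ is small enough, Lemma~\ref{lem:step}(i) gives $2\av{p_t-q_t}\le\sqrt\sigma$. Then Lemma~\ref{lem:step}(iii) and \eqref{eq:renew} prove (i) at $t$. As $s\le t/2$, finitely many steps lead from any $t$ to the range already covered. This proves (i), and it shows that $\omega\le C\sqrt{\sigma(t)}$ whenever $\sigma(t)\le\sigma_1$.

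We prove (ii). The map $q\mapsto qG((4\pi T)^{n/2}q)$ is $2$-Lipschitz. We apply Lemma~\ref{lem:basic}(ii) to the kernels $q_T$ and use Lemma~\ref{lem:step}(i) and (ii). This gives
\[
\cM(2t)\ge\cM(t)-C\sqrt{\sigma(t)} .
\]
The errors at the times $2^{-j}t$, $j\ge1$, form a geometric series with sum at most $C\sqrt{\sigma(t)}$. Finally, the short-time asymptotics of the heat kernel give $(4\pi t)^{n/2}p_t(x,\exp_x\sqrt t\,\xi)\to e^{-|\xi|^2/4}$ as $t\to0$. By Fatou's lemma,
\[
\liminf_{t\to0}\cM(t)\ge(4\pi)^{-n/2}\int_{\mathbb R^n}e^{-|\xi|^2/2}\,d\xi=2^{-n/2}.\qedhere
\]
\end{proof}

\section{Eigenvalue bounds}\label{sec:eigen}

We use the layers of the heat kernel as test functions and average over them, in the spirit of Kr\"oger \cite{Kro92}.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$ and volume $V$. Then for all $k\ge1$ and $t>0$,
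\begin{enumerate}[(i)]
\item $\displaystyle\lambda_k\le C_n\Big(\fint\rho+\Big(\frac kV\Big)^{2/n}\Big)$,
\item $\displaystyle\sum_{j\ge0}e^{-t\lambda_j}\ge\frac V{(4\pi t)^{n/2}}\Big(1-C_n\Big(t\fint\rho\Big)^{1/(400n)}\Big)$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to prove both claims with an arbitrary $\eps>\fint\rho$ in place of $\fint\rho$.

We prove (i). Let $b:=2^{-n/2}$ and $r:=b^2t/(2560n)$. By Theorem~\ref{thm:kernel}, there is $c_0>0$, depending only on $n$, such that $\eps t\le c_0$ implies
\[
\cM(t)\ge\tfrac34b,\qquad R(t,r)\le\tfrac18b .
\]
Put $\alpha:=b/8$ and $h_0:=\alpha^2(4\pi t)^{-n/2}$. Distinguishing the cases $Z\le\alpha$ and $Z>\alpha$, we see that $G(Z)\le2(1-\alpha^2/Z)_++2\alpha$. Therefore
\[
\av{(p_t-h_0)_+}\ge\tfrac14b .
\]
Let $U_{x,h}$ be the layers of $p_t$. Let $\varphi_j$ be a basis of eigenfunctions, orthonormal for the Riemannian volume, and put
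\[
c_j:=\int_{\{h>h_0\}}\Big(\int_{U_{x,h}}\varphi_j\Big)^2d\mu .
\]
We have $\vol(U_{x,h})\le1/h$ and $\int1_{U_{x,h}}\,d\mu=1$. So Cauchy--Schwarz gives $c_j\le1/h_0$. Parseval's identity and \eqref{eq:R} give
\[
\sum_jc_j=V\av{(p_t-h_0)_+}\ge\frac{bV}4,\qquad
\sum_j(1-e^{-r\lambda_j})c_j\le\frac V2R(t,r)\le\frac{bV}{16}.
\]
Since $1-1/e>1/2$, the indices with $\lambda_j>1/r$ contribute at most $bV/8$ to the first sum. Hence
\[
\#\{j:\lambda_j\le1/r\}\ge\frac{bVh_0}8=c_1Vt^{-n/2},
\]
where $c_1>0$ depends only on $n$. We choose
\[
\frac1t:=\max\Big(\frac\eps{c_0},\Big(\frac{k+1}{c_1V}\Big)^{2/n}\Big).
\]
Then $\lambda_k\le1/r=C/t$, which proves (i).

We prove (ii). As $G(Z)\le Z$,
\[
\cM(t/2)\le(2\pi t)^{n/2}\av{p_{t/2}^2}=\frac{(2\pi t)^{n/2}}V\sum_je^{-t\lambda_j}.
\]
If $\sigma(t/2)\le\sigma_1$, the claim follows from Theorem~\ref{thm:kernel}(ii). Otherwise its right-hand side is negative, provided that $C_n$ is large enough.
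\end{proof}

By H\"older's inequality, Theorem~\ref{thm:main}(i) holds with $(\fint\rho^p)^{1/p}$ in place of $\fint\rho$ for every $p\ge1$. At the critical exponent, it reads
\[
\lambda_kV^{2/n}\le C_n\Big(\Big(\int_M\rho^{n/2}\Big)^{2/n}+k^{2/n}\Big).
\]
The range $p\ge1$ cannot be enlarged.

\begin{proposition}\label{pro:sharp}
Let $n\ge2$ and $0<p<1$. There are closed $n$-manifolds $M_j$ with $\vol(M_j)\to\infty$, with $\fint_{M_j}\rho^p\to0$, and with $\inf_j\lambda_1(M_j)>0$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a Riemann surface of genus two. Let $\omega_1,\omega_2$ be a basis of its holomorphic one-forms; they have no common zero. The conformal metrics $g_j:=|\omega_1|^2+j^{-1}|\omega_2|^2$ have non-positive curvature, so $\int_\Sigma\rho=4\pi$ by Gauss--Bonnet. Their areas are bounded below, and $g_j\le g_1$. Away from the zeros of $\omega_1$, they converge smoothly to a flat metric. H\"older's inequality on small neighborhoods of these zeros gives $\fint_\Sigma\rho^p\to0$.

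The group $\pi_1(\Sigma)$ maps onto a free group of rank two, which has an expander family of finite quotients. By \cite{Bro86}, the corresponding covers $\Sigma_j$ satisfy $\inf_j\lambda_1(\Sigma_j,g_1)>0$. The Dirichlet energy is conformally invariant and $g_j\le g_1$, so $\lambda_1(\Sigma_j,g_j)\ge\lambda_1(\Sigma_j,g_1)$. We take $M_j:=(\Sigma_j,g_j)\times\mathbb R^{n-2}/\mathbb Z^{n-2}$.
\end{proof}

\section{Discussion and outlook}\label{sec:discussion}

Theorem~\ref{thm:main} shows that expansion has a price in average curvature: if $\vol(M_j)\to\infty$ and $\lambda_1(M_j)\ge\lambda$, then $\liminf_j\fint_{M_j}\rho\ge\lambda/C_n$. This is a Riemannian counterpart, with linear dependence on $\lambda$, of Salez's theorem that sparse expanders have negative curvature \cite{Sal22}. We do not know whether the linear bound holds for graphs, since Section~\ref{sec:cutoff} relies on the chain rule.

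There is also an extrinsic consequence. By the Gauss equation, a closed submanifold of Euclidean space of any codimension has $\rho\le C_n|\mathrm{II}|^2$. Its eigenvalues are therefore at most $C_n(\fint|\mathrm{II}|^2+(k/V)^{2/n})$.

We have not determined the best constants, and the exponent $1/(400n)$ comes from the method. Hyperbolic space suggests asking whether the factor in Theorem~\ref{thm:main}(ii) can be replaced by $\exp(-\frac{n-1}4t\fint\rho)$ when $n\ge3$. A related question is whether the bottom of the spectrum of the universal cover of a closed manifold is always at most $\frac{n-1}4\fint\rho$.

\end{document}
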